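\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Problem}[Thm]{Problem}
\newtheorem{Remk}[Thm]{Remark}

\begin{document}

\title{On Iarrobino's locus and elementary components of Hilbert schemes of points in three-space}
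\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe irreducible components of the Hilbert scheme of points of $\A^3$ whose general members are fat points on a surface of any given even multiplicity $2m\ge6$. The first one has length $400$, and every large even length $d$ carries at least a constant times $d^{1/3}$ of them. We also prove that Iarrobino's family of length $78$ gives a component of the punctual Hilbert scheme. It is a component of the whole Hilbert scheme provided that the Hilbert scheme of $77$ points has the expected dimension.
\end{abstract}

\keywords{Hilbert scheme of points, elementary component, compressed algebra, commuting matrices}
\subjclass[2020]{14C05, 13D10, 13E10, 15A27}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The \emph{Hilbert scheme of $d$ points} $\Hilb_d(\A^n)$ parametrizes the ideals $I\subset\CC[x_1,\dots,x_n]$ with
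\begin{equation}
\dim_\CC \CC[x_1,\dots,x_n]/I=d .
\end{equation}
The closure of the locus of $d$ distinct points is an irreducible component of dimension $nd$, the \emph{smoothable component}. A component is \emph{elementary} if each of its members is supported at a single point. Every component is obtained from elementary ones by taking disjoint unions \cite{Ia73}. The ideals supported at the origin form the \emph{punctual Hilbert scheme} $\Hilb_d(\A^n,0)$.

For $n\le2$ the smoothable component is the only one \cite{Fo}. For $n\ge4$ there are others exactly when $d\ge8$ \cite{IE,CEVV}, and many have been described (see e.g. \cite{Je19,GGGL}). For $n=3$ the Hilbert scheme is irreducible if $d\le11$ \cite{DJNT}. Iarrobino proved that it is reducible for large $d$ \cite{Ia72}, and later for $d\ge78$ \cite[Example 4.3]{Ia84}, by constructing a family $\cL_{78}$ with
\begin{equation}
\dim\cL_{78}=235>3\cdot78 .
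\end{equation}
Further families of large dimension in three variables come from the $2$-step ideals of Giovenzana, Giovenzana, Graffeo and Lella \cite{GGGL}, studied also by \v{S}ivic \cite{Si}.

Such a dimension count shows that a second component exists, but it does not identify one. For $n\ge4$, components are usually recognized by computing a tangent space. In three variables the tangent spaces along the known families are too large for this purpose; see \cite[Section 1]{Si}. The following questions are taken from Problems VII and XIV of Jelisiejew's list \cite{Je24}.

\begin{Problem}\label{prbm}
\begin{itemize}
\item[(a)] Describe an irreducible component of $\Hilb_d(\A^3)$ other than the smoothable one.
\item[(b)] Decide whether $\cL_{78}$ is an irreducible component.
\end{itemize}
\end{Problem}

Theorem \ref{main} solves (a), with components starting at $d=400$. We do not settle (b) completely. Theorem \ref{main78} gives a positive answer in the punctual Hilbert scheme. It also shows that a negative answer to (b) would force $\dim\Hilb_d(\A^3)>3d$ for some $d<78$. Figure \ref{table} collects the known and the new cases.

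Both theorems follow from an upper bound for the dimension of a family of ideals (Theorem \ref{bound}). To obtain it, we degenerate $\A^3$ to the product of a quadric cone and a line. A finite subscheme of this product gives a module on the cone together with an endomorphism. Modules at the vertex are counted by Lusztig's dimension formula for nilpotent varieties \cite{Lu}, so the problem reduces to bounding a space of endomorphisms. We work over $\CC$, and all statements concern the underlying reduced varieties.

\section{Components of $\Hilb_d(\A^3)$}\label{sect_main}

Let $S=\CC[x,y,z]$ and $\mm=(x,y,z)$. We call a triple of integers $(m,t,p)$ \defi{admissible} if
\begin{equation}\label{adm}
m\ge3,\qquad t\ge4m,\qquad m-2\le p\le m-1+\frac{m(t-4m)}2 .
\end{equation}
For such a triple we put
\begin{equation}\label{numbers}
T=t-m+3,\qquad b=mT-2p,\qquad d=mT(T-1)+\frac{m^3-m}3-2p .
\end{equation}
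Note that $b>0$. Consider the ideals
\begin{equation}\label{ideal}
I=(f,\ g_1,\dots,g_p,\ h_1,\dots,h_b)+\mm^{t+2},\qquad f\in\mm^{2m},\quad g_i\in\mm^t,\quad h_j\in\mm^{t+1},
\end{equation}
where the generators are general modulo $\mm^{t+2}$. We will see that they have colength $d$. Let $\cL(m,t,p)\subset\Hilb_d(\A^3)$ be the closure of the set of all their translates. Finally, set
\[
c_m=\sum_{i=1}^m\binom{2i+2}3=\frac{m(m+1)^2(m+2)}3,\qquad D(m,d)=(m+1)d-c_m+3 .
\]

\begin{Thm}[Elementary components]\label{main}
For every admissible triple, $\cL(m,t,p)$ is an elementary irreducible component of $\Hilb_d(\A^3)$. Its dimension is $D(m,d)$, which exceeds $3d$.
\end{Thm}

For example, take $(m,t,p)=(3,12,2)$. Then $I$ is generated by $\mm^{14}$, one general element of $\mm^6$, two of $\mm^{12}$ and thirty-two of $\mm^{13}$. These ideals and their translates are dense in a component of $\Hilb_{400}(\A^3)$ of dimension $1523$.

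We next recall Iarrobino's locus. Let $S$ act by differentiation on a second polynomial ring in three variables. In that ring take five polynomials of degree $7$ and two of degree $6$. Assume that the $15$ first derivatives of the former, together with the latter two, have linearly independent parts of degree $6$. These $22$ polynomials and all polynomials of degree at most $5$ span a space of dimension $78$ which is closed under differentiation. Its annihilator $I\subset S$ has local Hilbert function
\[
(1,3,6,10,15,21,17,5).
\]
The locus $\cL_{78}$ is the closure of the set of all translates of these ideals. It is irreducible, of dimension $5\cdot31+2\cdot11+5\cdot11+3=235$. The four terms count the span of the septic leading forms, the two additional sextics, the sextic parts of the five septics, and the support.

\begin{Thm}[Iarrobino's locus]\label{main78}
\begin{itemize}
\item[(a)] The members of $\cL_{78}$ supported at the origin form an irreducible component of $\Hilb_{78}(\A^3,0)$.
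\item[(b)] If $\dim\Hilb_{77}(\A^3)=3\cdot77$, then $\cL_{78}$ is an irreducible component of $\Hilb_{78}(\A^3)$.
\end{itemize}
\end{Thm}

\begin{figure}[!htb]
\centering
\begin{tabular}{|l|c|c|}
\hline
$(n,d)$&\textbf{Non-smoothable components of $\Hilb_d(\A^n)$}&\textbf{Reference}\\
\hline
$(\le2,\ \text{any})$&none&\cite{Fo}\\
\hline
$(\ge4,\ \ge8)$&explicit examples&\cite{IE,CEVV}\\
\hline
$(3,\ \le11)$&none&\cite{DJNT}\\
\hline
$(3,\ \ge78)$&at least one&\cite{Ia84}\\
\hline
$(3,\ 78)$&$\cL_{78}$, if $\dim\Hilb_{77}(\A^3)=231$&Thm. \ref{main78}\\
\hline
$(3,\ \ge400)$&an explicit one of dimension $3d+323$&Coro. \ref{all_d}\\
\hline
$(3,\ \text{large even})$&at least $\mathrm{const}\cdot d^{1/3}$ explicit elementary ones&Coro. \ref{even_d}\\
\hline
\end{tabular}
\caption{Components of Hilbert schemes of points.}
\label{table}
\end{figure}

\subsection{Preliminaries}\label{prelim}

Let $Q=xz-y^2$ and let $R=S/(Q)$ be the ring of the quadric cone. It is the even part of $\CC[u,v]$, with $x=v^2$, $y=uv$ and $z=u^2$. Fix $m\ge3$ and introduce a variable $\tau$ of degree $2$. For $\eps\in\CC$ consider the graded ring
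\begin{equation}
F^\eps=S[\tau]/(Q-\eps\tau,\ \tau^m).
\end{equation}
For $\eps\ne0$ it is $S/(Q^m)$. For $\eps=0$ it is
\[
F=R[\tau]/(\tau^m),
\]
a free $R$-module with basis $1,\tau,\dots,\tau^{m-1}$. The monomials $x^ay^jz^c\tau^i$ with $j\le1$ and $i<m$ form a basis of every $F^\eps$. We use them to identify $F^\eps$ with $F$ as a graded vector space. The multiplication then depends polynomially on $\eps$.

For computations we set $v=1$, so that $x,y,z$ become $1,u,u^2$. Call $a+4i$ the \defi{weight} of the monomial $u^a\tau^i$. Then the graded piece $F_j$ has the basis
\begin{equation}\label{basis}
\{u^a\tau^i\ |\ 0\le i<m,\ a\ge0,\ a+4i\le2j\},
\end{equation}
and multiplication by $x$ identifies $F_j$ with a subspace of $F_{j+1}$. We have $\dim F_j=\binom{j+2}2$ for $j<2m$, and $\dim F_j=m(2j-2m+3)$ for $j\ge2m-2$.

Let $\fg$ be the space of $R$-linear maps $\Psi\colon F\to F$ such that
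\[
\Psi(1)=0\qquad\text{and}\qquad\psi_i:=\Psi(\tau^i)\in F_0\oplus\dots\oplus F_{2i+1}\quad(1\le i<m).
\]
Its dimension is
\begin{equation}\label{dimg}
\dim\fg=\sum_{i=1}^{m-1}\binom{2i+4}3=c_m-4 .
\end{equation}

\begin{Def}
Let $P\subset F$ be an ideal of colength $d$.
\begin{itemize}
\item[(a)] We call $P$ a \defi{limit} of a closed set $\cC\subset\Hilb_d(\A^3)$ if there is an algebraic family of ideals $P^\eps\subset F^\eps$ of colength $d$, defined for $\eps$ near $0$, such that $P^0=P$ and the preimage of $P^\eps$ in $S$ belongs to $\cC$ for $\eps\ne0$.
\item[(b)] We call $w_1,\dots,w_k\in P$ a \defi{test set} for $P$ if no nonzero $\Psi\in\fg$ maps all the $w_i$ into $P$.
\end{itemize}
\end{Def}

\begin{Remk}\label{deg_one}
If $P$ and the $w_i$ are homogeneous, it suffices to check (b) for maps $\Psi$ that are homogeneous of degree $1$, that is, with $\psi_i\in F_{2i+1}$. Indeed, if $\Psi$ maps the $w_i$ into $P$, so does each homogeneous component $\Psi_j$ of $\Psi$. Here $j\le1$, and $x^{1-j}\Psi_j$ has degree $1$ and the same property. It is nonzero if $\Psi_j$ is, because $F$ is free over the domain $R$.
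\end{Remk}

For an $S$-module $M$ of finite length we write $e(M)=\dim_\CC\End_S(M)$. This function is upper semicontinuous in families. A test set bounds it for all quotients of $F/P$ at once.

\begin{Lem}\label{end}
Let $P\subset F$ be an ideal of colength $d$ with a test set of $k$ elements. If $P'\supset P$ is an ideal of colength $d-n$, then
\[
e(F/P')\le md-c_m+4-(m-k)n .
\]
\end{Lem}

\begin{proof}
Evaluation at the test set is a linear map
\[
\mathrm{ev}\colon\Hom_R(F,F/P')\to(F/P')^k .
\]
Its source has dimension $m(d-n)$, and its kernel contains $\End_S(F/P')$. Evaluation embeds $\fg$ in $(F/P)^k$, and the kernel of $(F/P)^k\to(F/P')^k$ has dimension $kn$. So the rank of $\mathrm{ev}$ is at least $\dim\fg-kn$. Now use \eqref{dimg}.
\end{proof}

We also need to count modules at a point of a surface. Part (a) of the next lemma is a matrix form of the count of Ellingsrud and Lehn \cite{EL}. The inequality \eqref{lusztig} behind part (b) is the affine $A_1$ case of Lusztig's dimension formula \cite[Theorem 12.3]{Lu}. The passage from modules on a du Val surface to quiver representations is standard; see e.g. \cite{CGGS}. We include the short proofs.

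\begin{Lem}\label{count}
\begin{itemize}
\item[(a)] The pairs of commuting nilpotent matrices that make $\CC^n$ a $\CC[u,v]$-module with exactly $\mu\ge1$ minimal generators form a variety of dimension at most $n^2-\mu$.
\item[(b)] The $R$-module structures on $\CC^n$ that are supported at the vertex form a variety of dimension at most $n^2$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) We use induction on $n$, the bound being valid for $n=\mu=0$ as well. We count modules $M$ together with a submodule $M'$ of codimension one. For a given $M$ there is a $(\mu-1)$-dimensional family of such $M'$. Suppose that $M'$ has $\mu'$ minimal generators. The hyperplane $M'\subset\CC^n$ depends on $n-1$ parameters, and its module structure on at most $(n-1)^2-\mu'$. Fix $w\notin M'$. Then $M$ is determined by the pair $(uw,vw)$, which lies in the kernel of
\[
M'\oplus M'\to M',\qquad(\alpha,\beta)\mapsto v\alpha-u\beta .
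\]
This map has rank $n-1-\mu'$, so its kernel has dimension $n-1+\mu'$. The three numbers add up to $n^2-1$. Subtracting $\mu-1$ gives the claim.

(b) Let $\Lambda(n_0,n_1)$ be the variety of pairs of commuting nilpotent operators $u,v$ on $M_0\oplus M_1=\CC^{n_0}\oplus\CC^{n_1}$ that map each summand into the other. We first show by induction on $n_0+n_1$ that
\begin{equation}\label{lusztig}
\dim\Lambda(n_0,n_1)\le2n_0n_1 .
\end{equation}
By nilpotency and symmetry, it suffices to treat the locus where $M_0'=uM_1+vM_1$ has a fixed codimension $k>0$ in $M_0$. The subspace $M_0'$ depends on $k(n_0-k)$ parameters, and the module $M_0'\oplus M_1$ on at most $2(n_0-k)n_1$. For each of $k$ vectors $w$ spanning a complement of $M_0'$, the pair $(uw,vw)$ lies in the kernel of the surjection $M_1\oplus M_1\to M_0'$ given by the same formula as above. The total is
\[
k(n_0-k)+2(n_0-k)n_1+k(2n_1-n_0+k)=2n_0n_1 .
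\]

Now let $M_0$ be an $R$-module of length $n$ supported at the vertex. It is the even part of the module $M_0\otimes_R\CC[u,v]=M_0\oplus M_1$. Here $M_1=uM_0+vM_0$, so $n_1=\dim M_1\le2n$. The group $\GL_{n_1}$ acts freely on the open subset of $\Lambda(n,n_1)$ where $M_1=uM_0+vM_0$, and it does not change the $R$-module structure of $M_0$. So the structures with a given $n_1$ depend on at most $2nn_1-n_1^2\le n^2$ parameters.
\end{proof}

\subsection{Outline of the proofs}\label{outline}

The main step is the following bound. We prove it in Subsection \ref{sect_bound}.

\begin{Thm}[Dimension bound]\label{bound}
Let $\cC\subset\Hilb_d(\A^3)$ be closed and irreducible. Suppose that $\cC$ has a limit $P\subset F$ with a test set of $k$ elements. Assume that
\begin{itemize}
\item[(i)] $k\le m-2$, or
\item[(ii)] every member of $\cC$ is supported at a single point.
\end{itemize}
Then $\dim\cC\le\max\{D(m,d),\,3d\}$.
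\end{Thm}

A limit of a closed set is also a limit of every larger closed set. So it remains to find one suitable limit for each of our families. This is done in Subsections \ref{sect_surface} and \ref{sect_78}.

\begin{proof}[Proof of Theorem \ref{main}]
We have $T\ge3m+3$ and $2p\le mT$, so
\[
d\ge mT(T-2)\ge3m(m+1)(3m+1).
\]
For $m\ge3$ this gives $(m-2)d\ge c_m$, and hence $D(m,d)>3d$.

By Proposition \ref{dim_family}, the set $\cL(m,t,p)$ is irreducible of dimension at least $D(m,d)$. By Propositions \ref{test_family} and \ref{dim_family}, it has a limit with a test set of $m-2$ elements. Let $\cC$ be an irreducible component of $\Hilb_d(\A^3)$ containing it. Case (i) of Theorem \ref{bound} gives $\dim\cC\le D(m,d)$. Thus $\cC=\cL(m,t,p)$, and its dimension is $D(m,d)$. It is elementary because being supported at a single point is a closed condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main78}]
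Take $m=3$, so that $c_3=80$ and $D(3,78)=235$. By Proposition \ref{test_78}, the locus $\cL_{78}$ has a limit with a test set. Let $\cC\supset\cL_{78}$ be closed and irreducible, with every member supported at a single point. Case (ii) of Theorem \ref{bound} gives $\dim\cC\le235$, so $\cC=\cL_{78}$. Applying this to the translates of a component of $\Hilb_{78}(\A^3,0)$ proves (a).

Suppose that a component $\cC$ of $\Hilb_{78}(\A^3)$ strictly contains $\cL_{78}$. Then $\dim\cC>3\cdot78$, and by the above $\cC$ is not elementary. Its general member is therefore a disjoint union of two schemes of lengths $d_1,d_2<78$. So $\dim\Hilb_{d_i}(\A^3)>3d_i$ for some $i$. Adding $77-d_i$ reduced points gives $\dim\Hilb_{77}(\A^3)>3\cdot77$. This proves (b).
\end{proof}

\subsection{Degeneration to the quadric cone}\label{sect_bound}

We count commuting matrices by projecting away one of them, so that the fibers lie in centralizers, as is customary for commuting varieties (see e.g. \cite{Gu}). The degeneration uses a second parameter $\eta$, which smooths the cone. Without it the bound would be larger by one.

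\begin{proof}[Proof of Theorem \ref{bound}]
\emph{Step 1: the special fiber.} For $(\eps,\eta)\in\CC^2$ let
\[
Y_{\eps,\eta}=\{Q=\eps\tau+\eta\}\subset\A^4=\operatorname{Spec}S[\tau].
\]
If $\eps\ne0$, the projection $Y_{\eps,\eta}\to\A^3$ is an isomorphism. Transporting subschemes by its inverse gives an injective morphism
\[
\cC\times\CC^*\times\CC\to\Hilb_d(\A^4)\times\CC^2 .
\]
The closure of the image is irreducible of dimension $\dim\cC+2$. Regard $P$ as an ideal of $S[\tau]$. Since $P$ is a limit of $\cC$, this closure contains $(P,0,0)$. Let $\cZ$ be an irreducible component of its intersection with $\{\eps=0\}$ that passes through $(P,0,0)$. By Krull's principal ideal theorem,
\begin{equation}\label{krull}
\dim\cZ=\dim\cC+1 .
\end{equation}
A point of $\cZ$ is an algebra $A=S[\tau]/J$ of length $d$ in which $Q$ equals the scalar $\eta$. Put $\delta=1$ if $\eta$ is nonconstant on $\cZ$. Otherwise $\eta$ vanishes on $\cZ$, and we put $\delta=0$.

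\emph{Step 2: counting parameters.} Decompose $A$ according to its support as an $S$-module:
\[
A=A_0\times A_1\times\dots\times A_l .
\]
Here $A_0$ is supported at the origin of $\A^3$ and may be zero. The factors $A_1,\dots,A_l$ are supported at distinct points other than the origin. These are smooth points of the surface $\{Q=\eta\}\subset\A^3$. Let $d_i$ be the length of $A_i$, and let $\mu_i$ be its minimal number of generators as an $S$-module. We restrict to a dense open subset of $\cZ$ on which $l$ and the numbers $d_i,\mu_i,e(A_i)$ are constant up to order. If $\delta=1$, we also require $\eta\ne0$ on this subset.

The algebras $A$ together with a basis form a variety of dimension $\dim\cZ+d^2$. Such a pair is determined by the following data on $\CC^d$:
\begin{itemize}
\item the value of $\eta$, with $\delta$ parameters;
\item a decomposition into subspaces of dimensions $d_0,\dots,d_l$, with $d^2-\sum d_i^2$ parameters;
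\item the $S$-module structure of $A_0$, with at most $d_0^2$ parameters by Lemma \ref{count}(b);
\item for each $i\ge1$, a smooth point of $\{Q=\eta\}$ and the $S$-module structure of $A_i$, with at most $2+d_i^2-\mu_i$ parameters by Lemma \ref{count}(a), applied in local coordinates at the point;
\item the action of $\tau$, which lies in $\End_S(A)$, with at most $\sum e(A_i)$ parameters;
\item the unit element, with at most $d$ parameters.
\end{itemize}
Adding these up, we obtain
\beg{equation}\label{param}
\dim\cZ\le d+\delta+e(A_0)+\sum_{i=1}^l\big(e(A_i)+2-\mu_i\big).
\end{equation}

We always have $e(A_i)\le\mu_id_i$. So if $i\ge1$ and $\mu_i\le2$, the $i$-th summand in \eqref{param} is at most $2d_i$. Let $n$ be the total length of these factors. Let $B$ be the product of $A_0$ and the remaining factors $A_i$ with $i\ge1$, and let $l'$ be the number of the latter. Then
\begin{equation}\label{param2}
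\dim\cZ\le d+e(B)+2n+\delta-l' .
\end{equation}
If $B=0$, this gives $\dim\cZ\le3d+1$, and we are done by \eqref{krull}. Assume from now on that $B\ne0$. If $\delta=1$, then $A_0=0$, and so $l'\ge1$. Hence $\delta-l'\le0$ in either case.

\emph{Step 3: specializing to $P$.} Consider the pairs of ideals $J\subset J'$ of $S[\tau]$ of colengths $d$ and $d-n$ such that $e(S[\tau]/J')\ge e(B)$. They form a closed subset of a Grassmann bundle over $\Hilb_d(\A^4)$, so their image in $\Hilb_d(\A^4)$ is closed. Since $B$ is a quotient of $A$, this image contains the general member of $\cZ$. Therefore it contains $P$. In other words, there is an ideal $P'\supset P$ of colength $d-n$ in $F$ with $e(B)\le e(F/P')$. Lemma \ref{end} and \eqref{param2} now give
\[
\dim\cZ\le D(m,d)+1-(m-2-k)n .
\]
In case (i) the last product is nonnegative. In case (ii) every member of $\cZ$ is supported at a single point, so $B\ne0$ forces $n=0$. In both cases \eqref{krull} gives $\dim\cC\le D(m,d)$.
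\end{proof}

\subsection{Fat points on a surface of multiplicity $2m$}\label{sect_surface}

Let $(m,t,p)$ be admissible. In the notation \eqref{numbers},
\[
\dim F_t=m(2T-3),\qquad\dim F_{t+1}=m(2T-1),
\]
and
\begin{equation}\label{colength}
\sum_{j=0}^{t+1}\dim F_j=\sum_{i=0}^{m-1}(t+2-2i)^2=mT^2+\frac{m^3-m}3=d+4p+b .
\end{equation}
Put $r=\dim F_{t+1}-3p-b=m(T-1)-p$. The conditions \eqref{adm} give
\begin{equation}\label{r_large}
r\ge3m^2+m+1\ge\max\Big\{31,\ \binom{2m+1}2\Big\}.
\end{equation}

\begin{Prop}\label{test_family}
There exist $g_1,\dots,g_p\in F_t$ and $h_1,\dots,h_b\in F_{t+1}$ with the following properties.
\begin{itemize}
\item[(a)] The $3p+b$ elements $xg_i,yg_i,zg_i,h_j$ of $F_{t+1}$ are linearly independent.
\item[(b)] The elements $g_1,\dots,g_{m-2}$ are a test set for $P=(g_1,\dots,g_p,h_1,\dots,h_b)+F_{\ge t+2}$.
\end{itemize}
\end{Prop}

\begin{proof}
We use the bases \eqref{basis}. Let $H\subset F_{t+1}$ be the span of the monomials of weight less than $6m$. Consider the monomials of $F_t$ whose weight is at least $6m$ and is congruent to $2t$ modulo $3$. Their number is
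\[
m\Big(\Big\lfloor\frac{2t-6m}3\Big\rfloor+1\Big)\ge2m+\frac{2m(t-4m)}3\ge p .
\]
Choose $p$ of them, $\alpha_1,\dots,\alpha_p$, such that
\[
\alpha_l=u^{2t-4(l-1)}\tau^{l-1}\qquad\text{for }1\le l\le m-2 .
\]
The products of the $\alpha_l$ with $1,u,u^2$ are $3p$ distinct monomials, and none of them lies in $H$.

Define elements $\beta_l\in F_t$ and subspaces $G_l\subset F_{t+1}$ by
\[
\beta_1=\tau+u^7\tau^2,\quad G_1=F_3\oplus u^7F_5,\qquad
\beta_l=\tau^{l+1},\quad G_l=F_{2l+3}\quad(2\le l\le m-2),
\]
and set $\beta_l=0$ for $l>m-2$. The two summands of $G_1$ have weights in $[0,6]$ and $[7,17]$ respectively, so the sum is direct. All the spaces $G_l$ and $R_1\beta_l$ lie in $H$. Moreover $\dim G_1=31$, and $\dim G_l\le\binom{2m+1}2$ for $l\ge2$. Thus $\dim G_l\le r$ by \eqref{r_large}.

Let $g_l=\alpha_l+\beta_l$, and let $U$ be the span of $g_1,\dots,g_p$. Reducing modulo $H$, we see that $\dim R_1U=3p$ and $R_1U\cap H=0$. Hence a general subspace $W\subset F_{t+1}$ of codimension $r$ containing $R_1U$ satisfies
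\begin{equation}\label{avoid}
W\cap G_l=0\qquad(1\le l\le m-2).
\end{equation}
Let $h_1,\dots,h_b$ be a basis of a complement of $R_1U$ in $W$. Then (a) holds, and $P=U\oplus W\oplus F_{\ge t+2}$.

For (b), let $\Psi\in\fg$ be homogeneous of degree $1$ with $\Psi(g_l)\in W$ for $l\le m-2$. Since $\Psi(1)=0$, we have $\Psi(\alpha_1)=0$. So
\[
\Psi(g_1)=\psi_1+u^7\psi_2\in G_1,
\]
and \eqref{avoid} gives $\psi_1=\psi_2=0$. Suppose that $2\le l\le m-2$ and $\psi_1=\dots=\psi_l=0$. Then $\Psi(\alpha_l)=0$, so $\Psi(g_l)=\psi_{l+1}\in G_l$, and \eqref{avoid} gives $\psi_{l+1}=0$. By induction $\Psi=0$. This proves (b) by Remark \ref{deg_one}.
\end{proof}

\begin{Prop}\label{dim_family}
The general ideal \eqref{ideal} has colength $d$. The set $\cL(m,t,p)$ is irreducible of dimension at least $D(m,d)$, and the ideal $P$ of Proposition \ref{test_family} is a limit of it.
\end{Prop}

\begin{proof}
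The tuples $(f,g_i,h_j)$ in \eqref{ideal}, taken modulo $\mm^{t+2}$, form a vector space. Let $f_{2m}$ denote the part of $f$ of degree $2m$. Let $\Omega$ be the open set of tuples for which $f_{2m}\ne0$ and the degree $t+1$ parts of $xg_i,yg_i,zg_i,h_j$ are linearly independent modulo $f_{2m}$.

Take a point of $\Omega$ and put $A=S/I$. The associated graded ring of $S_\mm/(f)$ is $S/(f_{2m})$, which has the same Hilbert function as $F$. The $4p+b$ elements $g_i,xg_i,yg_i,zg_i,h_j$ form a basis of $I/\big((f)+\mm^{t+2}\big)$. By \eqref{colength}, $A$ has length $d$. We also read off
\[
\dim\mm^{2m}A=d-\binom{2m+2}3,\qquad\dim\mm^tA=m(2T-3)-p+r,\qquad\dim\mm^{t+1}A=r .
\]
Since the length is constant, we obtain a morphism $\Omega\to\Hilb_d(\A^3,0)$.

Now regard the elements of Proposition \ref{test_family} as elements of $F^\eps$, and let $P^\eps$ be the ideal that they generate together with $F^\eps_{\ge t+2}$. The linear independence in Proposition \ref{test_family}(a) persists for $\eps$ near $0$. So the $P^\eps$ form a family of ideals of colength $d$ with $P^0=P$. For $\eps\ne0$, the preimage of $P^\eps$ in $S$ comes from a point of $\Omega$ with $f=Q^m$. Therefore $\Omega$ is nonempty, $\cL(m,t,p)$ is irreducible, and $P$ is a limit of it.

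Every tuple in the fiber of $\Omega$ over $I$ has its entries in $I$. Hence the image of $\Omega$ has dimension at least
\[
\dim\mm^{2m}A+p\dim\mm^tA+b\dim\mm^{t+1}A .
\]
Substituting $b=mT-2p$ and $r=m(T-1)-p$, we find that the last two terms add up to
\[
m^2T(T-1)-2mp=md-\frac{m^4-m^2}3 .
\]
Since $\frac{m^4-m^2}3+\binom{2m+2}3=c_m$, the image has dimension at least $(m+1)d-c_m$. The translations add three more dimensions.
\end{proof}

\subsection{The locus of length $78$}\label{sect_78}

Here $m=3$. We write $[u^a\tau^i]$ for the linear form on $F_7$ that takes the coefficient of $u^a\tau^i$.

\begin{Prop}\label{test_78}
The locus $\cL_{78}$ has a limit $P\subset F$ that admits a test set.
\end{Prop}

\begin{proof}
Let $\lambda_1,\dots,\lambda_5$ be linear forms on $F_7$, and let $W$ be their common kernel. The space
\[
K=\{w\in F_6\ |\ R_1w\subset W\}
\]
is cut out by the $15$ equations $\lambda_i(u^jw)=0$ with $0\le j\le2$. Let $F_6'\subset F_6$ be the span of the monomials not involving $\tau^2$. We claim that general $\lambda_1,\dots,\lambda_5$ have the following two properties.
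\begin{itemize}
\item[(1)] The $15$ equations are independent on $F_6'$. Moreover there are three elements $w_j=\rho_j+\sigma_j\tau$ of $K\cap F_6'$, with $\rho_j\in R_6$ and $\sigma_j\in R_4$, such that no nonzero $\psi\in F_3$ satisfies $\sigma_j\psi\in W$ for all $j$.
\item[(2)] No nonzero $\psi\in F_5$ satisfies $R_2\psi\subset W$.
\end{itemize}
Where the $15$ equations are independent on $F_6'$, the spaces $K\cap F_6'$ form a vector bundle. So both conditions are open, and it suffices to give one example for each.

For (1), take the forms
\[
[u^2],\qquad[u^5],\qquad[u^8],\qquad[u^{11}]+[u^2\tau],\qquad[u^8\tau].
\]
The equations determine the coefficients of $1,u,\dots,u^{11}$ and $u^6\tau,u^7\tau,u^8\tau$ in terms of the others, so they are independent. They are satisfied by $w_j=u^j(\tau-u^9)$ for $j=0,1,2$. Let $\psi\in F_3$ with $\psi,u\psi,u^2\psi\in W$. The first three forms show that the coefficients of $1,\dots,u^6$ in $\psi$ vanish. The fourth does the same for $\tau,u\tau,u^2\tau$. Hence $\psi=0$.

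For (2), take the forms
\[
[u^4],\qquad[u^9],\qquad[u^6\tau],\qquad[u^2\tau^2],\qquad[u^{14}]+[u\tau].
\]
Let $\psi\in F_5$ with $u^a\psi\in W$ for $0\le a\le4$. The first four forms show that all coefficients of $\psi$ vanish, except possibly those of $u^{10}$, $\tau$ and $u\tau$. The fifth form, applied with $a=4,1,0$, shows that these vanish too. This proves the claim.

Fix general forms $\lambda_i$. Then $\dim K=27-15=12$. By (1), the space $K$ contains an element of $u^a\tau^2+F_6'$ for each $0\le a\le4$. Choose a $10$-dimensional subspace $U\subset K$ containing these five elements and the three elements $w_j$. Then
\[
P=U\oplus W\oplus F_{\ge8}
\]
is an ideal of colength $78$. Suppose that $\Psi\in\fg$ is homogeneous of degree $1$ and maps the eight chosen elements into $W$. Since $\Psi(w_j)=\sigma_j\psi_1$, property (1) gives $\psi_1=0$. The other five elements then give $R_2\psi_2\subset W$, so $\psi_2=0$ by (2). By Remark \ref{deg_one}, the eight elements are a test set.

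Finally, the $15$ equations $xw,yw,zw\in W$ remain independent on $F_6^\eps$ for $\eps$ near $0$. Their solution spaces form a vector bundle, so $U$ extends to a subbundle $U^\eps$. Put $P^\eps=U^\eps\oplus W\oplus F^\eps_{\ge8}$. For $\eps\ne0$, its preimage in $S$ is a homogeneous ideal with Hilbert function $(1,3,6,10,15,21,17,5)$. The five septics that span its inverse system in degree $7$ are $\lambda_1,\dots,\lambda_5$, and their $15$ first derivatives are independent. So this ideal belongs to $\cL_{78}$.
\end{proof}

\begin{Remk}
For $m=3$, case (i) of Theorem \ref{bound} needs a test set with a single element. The maps of degree $1$ in $\fg$ form a space of dimension $31$, while $\dim(F/P)_7=5$ above. So no single element of $P_6$ is a test set. This is why Theorem \ref{main78}(b) has a hypothesis.
\end{Remk}

\subsection{Other lengths and commuting triples}

\begin{Coro}\label{all_d}
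Let $d\ge400$. The disjoint unions of a member of $\cL(3,12,2)$ and $d-400$ reduced points are dense in an irreducible component of $\Hilb_d(\A^3)$ of dimension $3d+323$. The matrices of multiplication by $x,y,z$ on these algebras, in arbitrary bases, are dense in an irreducible component of the variety of commuting triples of $d\times d$ matrices. That component has dimension $d^2+2d+323$.
\end{Coro}

\begin{proof}
Near a disjoint union, the Hilbert scheme is \'etale locally the product of the Hilbert schemes of the parts. So the first statement follows from Theorem \ref{main}, as $1523=3\cdot400+323$. Commuting triples together with a cyclic vector form a principal $\GL_d$-bundle over $\Hilb_d(\A^3)$ \cite[Proposition 3.7]{JS}. They also form an open subset of the product of $\CC^d$ and the variety of commuting triples. This gives the remaining statements.
\end{proof}

\begin{Coro}\label{even_d}
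There is a constant $\gamma>0$ such that, for every sufficiently large even $d$, the scheme $\Hilb_d(\A^3)$ has at least $\gamma d^{1/3}$ elementary components of the form $\cL(m,t,p)$.
\end{Coro}

\begin{proof}
For $3\le m\le d^{1/3}$ let
\[
\theta(m)=\frac12+\sqrt{\frac dm-\frac{m^2}3+\frac7{12}},\qquad\text{so that}\qquad m\theta(\theta-1)+\frac{m^3-m}3=d .
\]
Suppose that $m$ is an integer with $\theta(m)\ge8m$, and that the fractional part of $\theta(m)$ lies in $[3/4,7/8]$. Put
\[
T=\lceil\theta\rceil,\qquad t=T+m-3,\qquad p=\frac m2(T-\theta)(T+\theta-1).
\]
Then $2p=mT(T-1)+(m^3-m)/3-d$, which is even. Moreover $m\le p\le mT/4$ and $T\ge8m$. So $(m,t,p)$ is admissible, and the associated length is $d$. Different values of $m$ give different components, because $2m$ is the least order of vanishing of an element of the general ideal.

It remains to count such integers $m$. Write $m=\xi d^{1/3}$. As $d\to\infty$, uniformly for $\xi$ in a compact subset of $(0,1]$,
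\[
\frac{\theta(m)}m\to\sqrt{\xi^{-3}-1/3},\qquad
-\theta'(m)\to\varphi(\xi):=\frac{\xi^{-2}+2\xi/3}{2\sqrt{\xi^{-1}-\xi^2/3}} .
\]
Both limits are continuous in $\xi$ and tend to infinity as $\xi\to0$. Choose an integer $N$ and a closed interval of positive length on which the first limit exceeds $8$ and $N+1/16<\varphi<N+1/8$. For large $d$ and $\xi$ in this interval, replacing $m$ by $m+1$ lowers $\theta$ modulo $1$ by an amount between $1/16$ and $1/8$. Hence among any $17$ consecutive integers $m$ in this range, at least one has the required properties. The range has length proportional to $d^{1/3}$, so Theorem \ref{main} gives the result.
\end{proof}

\end{document}
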